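\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\image}{\operatorname{im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Aff}{\operatorname{Aff}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{thmintro}{Theorem}
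\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Universal analytic foliations:\\ every manifold is a leaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every connected smooth manifold is diffeomorphic to a leaf of a foliation of a closed manifold. This answers a question of Sondow from 1975. In codimension one the statement is known to be false.

More precisely, for each $n$ we construct a single real-analytic foliation of a closed connected manifold of dimension $15n+10$ which has all connected $n$-manifolds among its leaves. The proof uses a cover with finitely many colors and stores the data belonging to each color in one initial value of a differential equation.
\end{abstract}

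\tableofcontents

\section{Introduction}

Our starting point is the following theorem of Ghys. Similar examples were found independently by Inaba, Nishimori, Takamura and Tsuchiya \cite{INTT}.

\begin{thm*}[\cite{Ghys}]
For every $n\ge 3$ there is a connected $n$-manifold which is not homeomorphic to a leaf of any codimension one foliation of a compact manifold.
\end{thm*}

This theorem addresses Sondow's question \cite{Sondow} of which manifolds\footnote{Manifolds are smooth, Hausdorff, second countable and without boundary. Foliations have no singularities.} occur as leaves of foliations of compact manifolds. Further non-leaves in codimension one were constructed by Attie and Hurder \cite{AH}, Souza and Schweitzer \cite{SS}, and Meni\~no Cot\'on and Schweitzer \cite{MS}. Their arguments depend on the transversal being one-dimensional. They leave open whether there is a manifold which is not a leaf in any codimension.

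We will show that there is none. In fact one foliation serves for all manifolds of a given dimension, and it can be taken real-analytic.

\begin{thmintro}[Theorem~\ref{thm:main}]\label{A}
For every $n\ge 1$ there is a closed connected real-analytic manifold $X_n$ of dimension $15n+10$ with an $n$-dimensional real-analytic foliation $\cF_n$ that has the following property.

Every connected $n$-manifold is diffeomorphic to a leaf of $\cF_n$. The leaf can be chosen embedded and without holonomy.
\end{thmintro}

No finiteness or tameness is assumed. For example, the leaves of $\cF_4$ include all closed connected $4$-manifolds, all exotic $\IR^4$'s, and all the four-dimensional smooth non-leaves mentioned above.

\begin{corintro}[Corollary~\ref{cor:sondow}]
Let $M$ be a connected $n$-manifold and let $q\ge 14n+10$.

Then $M$ is diffeomorphic to a leaf of a real-analytic foliation of codimension $q$ on a closed manifold.
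\end{corintro}

Let us compare this with the closest earlier results. Cantwell and Conlon \cite{CC} proved that every surface is a leaf of a smooth foliation of some closed $3$-manifold. To our knowledge it was not known for any $n\ge3$ that all $n$-manifolds are leaves, even with the foliation and its codimension depending on the manifold. \'Alvarez L\'opez and Barral Lij\'o \cite{AB1,AB2} realized every connected Riemannian manifold of bounded geometry as a leaf of a compact \emph{foliated space}. By Greene's theorem \cite{Greene} this covers all diffeomorphism types, but the ambient space is not required to be a manifold. In the other direction, Attie and Hurder \cite{AH} and Zeghib \cite{Zeghib} gave metrics of bounded geometry which are not quasi-isometric to leaves of $C^1$-foliations of compact manifolds in any codimension. So the metric cannot be prescribed in Theorem~\ref{A}. Our codimension grows with $n$, and we do not decide whether a fixed codimension suffices for all manifolds; see Question~\ref{q:codim}.

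We now describe the proof. The guiding idea comes from Engel's work on uniform index theory \cite[Lemma 2.14 and Section 3.3]{Engel}. He colors a cover of a manifold of bounded geometry with finitely many colors so that the sets of each color are disjoint. Thanks to the uniform bounds, the data on all sets of one color form a single bounded sequence, and a problem with infinitely many pieces is solved in finitely many steps. We use the same principle to trade infinitely many pieces for finitely many \emph{dimensions}. We embed a given manifold with bounded geometry into $\IR^{2n+1}$ and cover that space by unit cubes of $2n+2$ colors. Up to a harmless error, the position of the manifold in one cube is described by a letter from a finite alphabet. The whole sequence of letters of one color is then written into one initial value of an algebraic differential equation that does not depend on the manifold. This gives the following result.

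\begin{thmintro}[Theorem~\ref{thm:algebraic}]\label{C}
There is a nonsingular real algebraic variety of dimension $11n+7$ with an algebraic foliation which has every connected $n$-manifold as a leaf.
\end{thmintro}

This variety is not compact, and the foliation will in general have singularities on a compactification. The last step removes them without changing the old leaves.

\begin{thmintro}[Theorem~\ref{thm:closing}]\label{D}
Let $V$ be a nonsingular real algebraic variety with an algebraic foliation.

Then there is a closed manifold $W$ such that $V\times W$, foliated by the sets $L\times\{w\}$ for $L$ a leaf of $V$, is an open saturated subset of a real-analytic foliation of a closed manifold.
\end{thmintro}

\paragraph{Other sources of ideas}
Separating the cubes of one color by a sum of functions of one variable is the device behind Kolmogorov's superposition theorem \cite{Kolmogorov}, which Buck \cite{Buck} applied to differential equations. Algebraic differential equations with dense sets of solutions, and the storage of a sequence in one real parameter, appear in work of Rubel \cite{Rubel}, Boshernitzan \cite{Bosh}, and Bournez and Pouly \cite{BP}. The equations in Lemma~\ref{lem:stable} follow Nash \cite{Nash}. Colorings are also used, in a different way, in \cite{AB2}. The proof of Theorem~\ref{D} is related to Reeb's turbulization and to the rescaled vector fields of Mazzeo and Melrose \cite{MM}.

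\section{Review of background material}

In Section~\ref{sec:flat} we embed manifolds with bounded geometry into Euclidean space and describe the image by equations that are stable under perturbation. Section~\ref{sec:bricks} introduces the colored cover, and Section~\ref{sec:varieties} collects the facts from real algebraic geometry that we use.

Throughout, $n\ge1$ is fixed and $N:=2n+1$. Constants implicit in $O(\cdot)$ depend only on $n$. For a smooth map $\Psi$ we write $\|\Psi\|_x:=|\Psi(x)|+|d\Psi(x)|$. We denote by $B_R$ the open ball of radius $R$ about $0\in\IR^N$, by $\Sym(N)$ the symmetric $N\times N$-matrices, and by $\Gr\subset\Sym(N)$ the Grassmannian of orthogonal projections of rank $N-n$. Finally we set
\[\IE:=\Sym(N)\times\IR^N,\qquad C_T:=\{x\in\IR^N : \min_p x_p\ge T,\ \max_p x_p\le 2\min_p x_p\}.\]

\subsection{Submanifolds of bounded geometry}\label{sec:flat}

\begin{defn}
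Let $0<\eta\le1$. A properly embedded $n$-dimensional submanifold $M\subset\IR^N$ is \emph{$\eta$-flat} if
\begin{itemize}
\item $(m,\nu)\mapsto m+\nu$ maps the normal vectors of length less than $N+1$ diffeomorphically onto an open set $U_M$, and
\item the function $f(m+\nu):=\frac12|\nu|^2$ satisfies $|D^3f|\le\eta$ and $|D^4f|\le\eta$ on $U_M$.
\end{itemize}
In this case we put $\Psi_M:=(\Hess f,\nabla f)\colon U_M\to\IE$.
\end{defn}

Thus $U_M$ is the open $(N+1)$-neighborhood of $M$, and $f$ is half the squared distance to $M$. We have $\nabla f(m+\nu)=\nu$, and $\Hess f(m)$ is the projection $P_m$ onto the normal space at $m$. It follows that
\begin{equation}\label{eq:Lambda}
\|\Psi_M\|_{C^2(U_M)}\le\Lambda
\end{equation}
for a constant $\Lambda$ depending only on $n$.

The point $x_0$ and the radius $R$ in the next lemma are only needed to make the ambient manifold in Theorem~\ref{A} connected.

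\begin{lem}\label{lem:embed}
Let $0<\eta\le 1$ and $T>0$. There is a point $x_0\in\IR^N$ with the following property.

For every $R>0$ one can assign to each connected $n$-manifold $M$ an $\eta$-flat submanifold $M'\subset\IR^N$ diffeomorphic to $M$, in such a way that $U_{M'}\subset C_T$, that $x_0\in M'$, and that $M'\cap B_R$ does not depend on $M$.
\end{lem}

\begin{proof}
We cut $M$ into compact pieces, enlarge each piece, and join the pieces by long cones.

The open cone $C:=\{0<\max_p x_p<\frac32\min_p x_p\}$ meets the unit sphere in a set diffeomorphic to $\IR^{2n}$. Fix such a diffeomorphism. By Whitney's theorem \cite{Whitney} there is an embedding $\iota\colon M\to\IR^{2n}\cong C\cap S^{N-1}$. After flattening the image near one point and applying an affine map of $\IR^{2n}$, we may assume that it contains the disk of radius $3$ in $\IR^n\times0$. Choose a proper smooth function $t\colon M\to[0,\infty)$ which is the squared norm on the disk of radius $2$ and is greater than $1$ outside the unit disk. Choose regular values $t_0=-1$ and $1=t_1<t_2<\cdots\to\infty$ of $t$, where values that are not attained count as regular.

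For $i\ge0$ let $\vartheta_i\colon\IR\to\IR$ be smooth, equal to $t_i$ on $(-\infty,0]$, equal to $t_{i+1}$ on $[1,\infty)$, and with positive derivative on $(0,1)$. We use the same $\vartheta_0$ for all $M$. Put
\[M_i:=\{e^s\iota(p): t(p)=\vartheta_i(s)\}.\]
The critical values of $\vartheta_i$ are regular values of $t$, so $M_i$ is a properly embedded submanifold of $\IR^N\setminus 0$. It agrees with a cone over a closed manifold in each of the regions $|x|\le1$ and $|x|\ge e$. By compactness and homogeneity there is a constant $K_i$ such that the normal disks of radius $|m|/K_i$ at the points $m\in M_i$ form a tubular neighborhood, on which
\begin{equation}\label{eq:scale}
|D^kf|(m+\nu)\le K_i|m|^{2-k}\qquad(k=3,4).
\end{equation}
Every dilate of $M_i$ has these properties with the same $K_i$. Note that $M_0$ does not depend on $M$.

Let $s_0,s_1,\ldots$ be numbers with $s_{i+1}\ge s_i+4$, and set $s_{-1}:=-\infty$. The formulas $\vartheta(s):=\vartheta_i(s-s_i)$ for $s_{i-1}+1\le s\le s_{i+1}$ are consistent and define a smooth function on $\IR$. Put
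\[\widetilde M:=\{(p,s)\in M\times\IR: t(p)=\vartheta(s)\},\qquad M':=\{e^s\iota(p):(p,s)\in\widetilde M\}.\]
The function $s$ is proper and greater than $s_0$ on the manifold $\widetilde M$. Hence $M'$ is a properly embedded copy of $\widetilde M$ in $\IR^N$.

The projection $\widetilde M\to M$ is a diffeomorphism over the complement of the levels $t^{-1}(t_i)$. For a small interval $J_i$ around $t_i$ we have $t^{-1}(J_i)\cong t^{-1}(t_i)\times J_i$, and over this collar the projection is
\[\id\times\vartheta\colon t^{-1}(t_i)\times\vartheta^{-1}(J_i)\to t^{-1}(t_i)\times J_i.\]
Replacing $\vartheta$ here by a diffeomorphism of intervals which agrees with it near the ends, we obtain $\widetilde M\cong M$.

Every $m\in M'$ satisfies $s_i-2\le\log|m|\le s_{i+1}-2$ for some $i\ge0$. Then $M'$ coincides with $e^{s_i}M_i$ in the ball of radius $|m|/2$ about $m$. If each $s_i$ is large enough in terms of $K_i$ and $\eta$, the tubular neighborhoods above and \eqref{eq:scale} therefore show that $M'$ is $\eta$-flat. Since $M'\subset C$, we also get $U_{M'}\subset C_T$ if $s_0$ is large in terms of $T$.

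The conditions on $s_0$ involve neither $M$ nor $R$. Fix $s_0$, and fix a point $x_0\in e^{s_0}M_0$ with $|x_0|\le e^{s_0+1}$. If we also require $e^{s_1}\ge R$, then $M'\cap B_R=e^{s_0}M_0\cap B_R$.
\end{proof}

Next we recover $M$ from an approximation of $\Psi_M$. Let $\cE\to\Gr$ be the vector bundle with fibers
\[\cE_P:=\Hom(\image P,\ker P)\oplus\image P.\]
Its rank is $(n+1)(N-n)=\dim(\IR^N\times\Gr)-n$. A smooth map $\Psi=(A,u)\colon\IR^N\to\IE$ gives a section of $\cE$ over $\IR^N\times\Gr$ by
\begin{equation}\label{eq:section}
\sigma_\Psi(x,P):=\big((1-P)A(x)P,\ Pu(x)\big).
\end{equation}
We call a zero of $\sigma_\Psi$ \emph{good} if $d\sigma_\Psi$ is onto $\cE_P$ there and its kernel projects injectively to $\IR^N$. The good zeros form an $n$-manifold.

\begin{lem}\label{lem:stable}
There is an $\eta\in(0,1]$, depending only on $n$, with the following property. Let $M$ be $\eta$-flat, let $\Delta_m$ be the closed normal disk of radius $1$ at $m\in M$, and assume that $\Psi=(A,u)$ satisfies $\|\Psi-\Psi_M\|_x\le\eta$ for all $x\in\Delta_m$.

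Then for $x\in\Delta_m$ the spectral projection $P(x)$ of $A(x)$ for the eigenvalues greater than $\frac12$ lies in $\Gr$, and $\sigma_\Psi$ has exactly one zero of the form
\[z(m,\Psi)=(x,P(x)),\qquad x\in\Delta_m.\]
This zero is good and satisfies $|x-m|\le\frac12$. As long as the hypothesis holds, it depends smoothly on $m$ and on any parameters on which $\Psi$ depends smoothly.
\end{lem}

\begin{proof}
On $\Delta_m$ we have $A-P_m=O(\eta)$ and $dA=O(\eta)$. For small $\eta$ the matrix $A(x)$ thus has $N-n$ eigenvalues near $1$ and $n$ eigenvalues near $0$. So $P(x)$ is smooth near $\Delta_m$, and $P-P_m=O(\eta)$ and $dP=O(\eta)$ on $\Delta_m$. In particular $P_m$ is injective on $\image P(x)$.

The first component of $\sigma_\Psi(x,P(x))$ vanishes identically. The second vanishes at $x=m+\nu$ if and only if
\[F(\nu):=P_m\,P(m+\nu)\,u(m+\nu)=0.\]
Since $\nabla f(m+\nu)=\nu$, the map $F$ is $O(\eta)$-close in $C^1$ to the identity of the unit ball of the normal space. For small $\eta$ the map $\id-F$ is a contraction of this ball into the ball of radius $\frac12$. Hence $F$ has exactly one zero, and $dF$ is invertible there. The implicit function theorem gives the smooth dependence.

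It remains to see that the zero is good. The tangent vectors of $\Gr$ at $P=P(x)$ are the matrices $Y+Y^{t}$ with $Y\in\Hom(\image P,\ker P)$. The derivative of $(1-P)AP$ in this direction is $A_0Y-YA_1$, where $A_0$ and $A_1$ are the restrictions of $A(x)$ to $\ker P$ and $\image P$. These have disjoint spectra, so $Y\mapsto A_0Y-YA_1$ is bijective. The first component of $d\sigma_\Psi$ is therefore onto, and its kernel is the tangent space of the graph of $P(\cdot)$. On that space the second component is $d(Pu)$, which is onto $\image P$ because $dF$ is invertible. So $d\sigma_\Psi$ is onto, and its kernel is tangent to a graph over $\IR^N$.
\end{proof}

\subsection{A cover with finitely many colors}\label{sec:bricks}

For $j\in\{0,\ldots,N\}$ put $o_j:=j/(N+1)$. A \emph{brick of color $j$} is a cube
\[Q=b_Q+[0,1]^N\qquad\text{with } b_Q\in\IZ^N+(o_j,\ldots,o_j).\]
Its center is denoted by $c_Q$. The $\IZ^N$-periodic trigonometric polynomial
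\[w_j(x):=\prod_{p=1}^N\sin^2\pi(x_p-o_j)\]
is positive exactly on the interiors of the bricks of color $j$, and these interiors are disjoint. Inside such a brick, $w_j$ does not increase along rays from the center.

A coordinate $x_p$ is congruent modulo $\IZ$ to at most one $o_j$. There are $N$ coordinates and $N+1$ colors, so the sets $\{w_j>0\}$ cover the torus $\IR^N/\IZ^N$. We fix a subordinate smooth partition of unity $\chi_0,\ldots,\chi_N$ on the torus and a number $\kappa>0$ such that
\begin{equation}\label{eq:kappa}
w_j\ge\kappa\quad\text{on }\supp\chi_j.
\end{equation}

\subsection{Real algebraic varieties}\label{sec:varieties}

Our reference is \cite[Chapter 3]{BCR}. By a \emph{variety} we mean a Zariski locally closed subset of some $\IR^m$. A map on a variety is \emph{regular} if its components are quotients of polynomials whose denominators have no zeros on the variety. This is a Zariski local property. Every variety is biregularly isomorphic to a Zariski closed one.

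A variety in $\IR^m$ is \emph{nonsingular of dimension $d$} if, Zariski locally, it is the zero set of $m-d$ regular functions with independent differentials. It is then a real-analytic $d$-manifold. Spheres and Grassmannians of orthogonal projections are compact nonsingular varieties.

A subbundle of a trivial bundle is \emph{algebraic} if the orthogonal projection onto its fibers is a regular map. By Cramer's rule, kernels and images of regular bundle maps of constant rank are algebraic. An \emph{algebraic foliation} of a nonsingular variety $V$ is an integrable algebraic subbundle of $TV$. Its leaves need not be algebraic.

We use resolution of singularities in the following form.

\begin{thm}[Hironaka \cite{Hironaka}]\label{thm:hironaka}
Let $Y$ be a compact real algebraic set, and let $V\subset Y$ be Zariski open, Zariski dense and nonsingular of dimension $d$.

Then there is a compact nonsingular variety $Z$ of dimension $d$ and a regular map $Z\to Y$ which is a biregular isomorphism over $V$, and such that the preimage of $V$ is Zariski dense in $Z$.
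\end{thm}

\begin{cor}\label{cor:compactify}
Let $V$ be a nonsingular variety of dimension $d$ and $\gamma$ a regular map from $V$ to a Grassmannian.

Then $V$ can be identified with a Zariski open subset of a compact nonsingular variety $Z$ such that $\gamma$ extends regularly to $Z$ and $V$ is dense in the manifold $Z$.
\end{cor}

\begin{proof}
Realize $V$ as a Zariski closed subset of $\IR^m\cong S^m\setminus\{\infty\}$. The graph of $\gamma$ is isomorphic to $V$ and is Zariski open in its Zariski closure $Y$ in the product of $S^m$ and the Grassmannian. Apply Theorem~\ref{thm:hironaka}. The set $Z\setminus V$ has dimension less than $d$, so it is nowhere dense in $Z$.
\end{proof}

\section{Uniform approximation with finitely many parameters}

The goal of this section is Theorem~\ref{thm:approx}. It says that a single family of maps, with one real parameter for each color, approximates all maps satisfying the bound \eqref{eq:Lambda}. In Section~\ref{sec:separate} we construct for each color a function which is almost constant on the bricks of that color, away from their walls, and takes well separated values on different bricks. In Section~\ref{sec:approx} we use these functions to attach arbitrary letters to the bricks.

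\subsection{Separating the bricks of one color}\label{sec:separate}

Put $y(t):=4^{Nt}$ and $\lambda(t):=\exp(y(t)^3)$. For each color $j$ define
\begin{equation}\label{eq:h}
S_j(t):=\int_0^t\frac{y(s)\,\lambda(s)}{1+\lambda(s)^2\sin^2\pi(s-o_j)}\,ds,\qquad h_j(x):=\sum_{p=1}^N4^pS_j(x_p).
\end{equation}
The function $S_j$ is an analytic staircase with very sharp steps at the points of $\IZ+o_j$. Note that $h_j\ge0$ on $C_T$ for $T>0$.

\begin{lem}\label{lem:separate}
Let $B,\delta>0$. If $T$ is large enough, then the following holds for every color $j$.
\begin{enumerate}
\item\label{sep1} If $Q\neq Q'$ are bricks of color $j$ contained in $C_T$, then $|h_j(c_Q)-h_j(c_{Q'})|\ge B$.
\item\label{sep2} On $C_T$ we have $w_j\,|d(e^{h_j})|\le\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $j$. Put $\tau_k:=k+o_j$, $y_k:=y(\tau_k)$ and $\lambda_k:=\lambda(\tau_k)$. Let $\mu_k:=S_j(\tau_k+\frac12)-S_j(\tau_k-\frac12)$ be the height of the $k$th step. We claim that
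\begin{equation}\label{eq:mass}
\frac{\mu_k}{y_k}=\int_{-1/2}^{1/2}\frac{4^{Ns}\,\lambda(\tau_k+s)}{1+\lambda(\tau_k+s)^2\sin^2\pi s}\,ds\ \longrightarrow\ 1\qquad(k\to\infty).
\end{equation}
For $|s|\le y_k^{-4}$ we have $y(\tau_k+s)^3-y_k^3=O(y_k^{-1})$. In this range the integrand is therefore $(1+o(1))\,\lambda_k/(1+\pi^2\lambda_k^2s^2)$, uniformly in $s$. As $\lambda_ky_k^{-4}\to\infty$, the range contributes $1+o(1)$. For the remaining $s$ the integrand is at most
\[\frac{2^N}{\lambda(\tau_k+s)\sin^2\pi s}=O\big(y_k^8\exp(-8^{-N}y_k^3)\big),\]
which tends to $0$. This proves \eqref{eq:mass}. Summing a geometric series, we also obtain $S_j(t)=O(y(t))$ for $t\ge0$.

The difference in Point~\ref{sep1} is a sum of terms $\pm4^p\mu_k$ over a non-empty set of distinct pairs $(k,p)$ with $\tau_k\ge T$ and $1\le p\le N$. For large $T$, the number $4^p\mu_k$ lies between $0.9$ and $1.1$ times $4^{No_j}4^{Nk+p}$. The integers $Nk+p$ are distinct. If $r$ is the largest one that occurs, then the sum has absolute value at least
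\[4^{No_j}\,4^r\,(0.9-1.1/3)\ge 4^r/2.\]
This tends to infinity with $T$.

For Point~\ref{sep2} let $x\in C_T$ and put $Y:=y(\min_px_p)$. Then $Y\le y(x_p)\le Y^2$ for all $p$, so $h_j(x)=O(Y^2)$. From $w_j(x)\le\sin^2\pi(x_p-o_j)$ we get
\[0\le w_j\,\partial_ph_j\le 4^p\,y(x_p)/\lambda(x_p)\le4^NY^2e^{-Y^3}.\]
Hence $w_j|d(e^{h_j})|\le O(Y^2)\exp(O(Y^2)-Y^3)$. Since $Y\ge4^{NT}$, this is at most $\delta$ for large $T$.
\end{proof}

We also need a standard property of lacunary sequences.

\begin{lem}\label{lem:lacunary}
Let $I_1,I_2,\ldots\subset S^1$ be closed arcs of length $\ell\in(0,2\pi)$. Let $a_1\ge1$ and $a_{k+1}\ge(1+2\pi/\ell)\,a_k$ for all $k$.

Then there are closed intervals $[0,4\pi]\supset J_1\supset J_2\supset\cdots$ such that $e^{i\alpha a_k}\in I_k$ for all $\alpha\in J_k$. For a fixed sequence $(a_k)$, the interval $J_k$ depends only on $I_1,\ldots,I_k$.
\end{lem}

\begin{proof}
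Put $J_0:=[0,4\pi]$. Inductively, $a_kJ_{k-1}$ has length at least $2\pi+\ell$, so it contains a lift of $I_k$ to $\IR$. Define $J_k$ by letting $a_kJ_k$ be the leftmost such lift. Then $a_{k+1}J_k$ has length $\ell a_{k+1}/a_k\ge2\pi+\ell$.
\end{proof}

\subsection{The approximation theorem}\label{sec:approx}

We identify $\IR^N/\IZ^N$ with $(S^1)^N$. For a trigonometric polynomial $\Theta\colon(S^1)^N\times(S^1)^{N+1}\to\IE$ and $\alpha=(\alpha_0,\ldots,\alpha_N)\in[0,4\pi]^{N+1}$ we put
\begin{equation}\label{eq:family}
\varphi_j:=\alpha_je^{h_j},\qquad\Psi_\alpha(x):=\Theta\big(e^{2\pi ix_1},\ldots,e^{2\pi ix_N};\,e^{i\varphi_0(x)},\ldots,e^{i\varphi_N(x)}\big).
\end{equation}
A \emph{bounded pair} $(U,\Psi)$ consists of an open set $U\subset\IR^N$ and a smooth map $\Psi\colon U\to\IE$ with $\|\Psi\|_{C^2}\le\Lambda$. A point $x$ is \emph{deep in $U$} if all bricks containing $x$ lie in $U$.

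\begin{thm}\label{thm:approx}
Let $\eta>0$. There are a number $T>0$, a trigonometric polynomial $\Theta$, and parameters $\alpha(U,\Psi)\in[0,4\pi]^{N+1}$ for all bounded pairs with $U\subset C_T$, such that the following holds.
\begin{enumerate}
\item\label{app1} For $\alpha=\alpha(U,\Psi)$ we have $\|\Psi_\alpha-\Psi\|_x\le\eta$ at all points $x$ deep in $U$.
\item\label{app2} For every bounded set $K\subset\IR^N$ there is an $R>0$ with this property: if $(U,\Psi)$ and $(U',\Psi')$ agree inside $B_R$, then $\|\Psi_\alpha-\Psi\|_x\le\eta$ for all $x\in K$ deep in $U$ and all $\alpha$ on the segment from $\alpha(U,\Psi)$ to $\alpha(U',\Psi')$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\varepsilon>0$. It will be chosen at the end in terms of $n$ and $\eta$.

\emph{The alphabet.} By the Arzel\`a--Ascoli theorem there are finitely many smooth maps $g_1,\ldots,g_r\colon[0,1]^N\to\IE$ such that every smooth map on $[0,1]^N$ of $C^2$-norm at most $\Lambda$ is $\varepsilon$-close in $C^1$ to one of them. Choose disjoint closed arcs $I'_1,\ldots,I'_r\subset S^1$ of a common length $3\ell$, and let $I_l$ be the middle third of $I'_l$. Choose a smooth map $g\colon[0,1]^N\times S^1\to\IE$ with $g(\cdot,\zeta)=g_l$ for $\zeta\in I_l'$.

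\emph{The choice of $\Theta$ and $T$.} For $x$ in a brick $Q$ of color $j$ put
\[G_j(x,\zeta):=\frac{\chi_j(x)}{w_j(x)}\,g(x-b_Q,\zeta),\]
read as $0$ outside $\supp\chi_j$. By \eqref{eq:kappa} this is a smooth map on $\IR^N/\IZ^N\times S^1$. Choose a trigonometric polynomial $\Theta_j$ which is $\varepsilon$-close to $G_j$ in $C^1$, and set
\[\Theta(x;\zeta_0,\ldots,\zeta_N):=\sum_{j=0}^Nw_j(x)\,\Theta_j(x,\zeta_j).\]
Choose $T$ by Lemma~\ref{lem:separate}, with $B=\log(1+2\pi/\ell)$ and with $\delta$ so small that for all $\alpha_j\in[0,4\pi]$
\begin{equation}\label{eq:slow}
w_j\,|d\varphi_j|\le\min\{1,\ \kappa\ell/\sqrt N\}\quad\text{on }C_T.
\end{equation}

\emph{The choice of $\alpha$.} Let $(U,\Psi)$ be given. To a brick $Q\subset U$ we assign the least letter $l(Q)$ for which $g_{l(Q)}(\cdot-b_Q)$ is $\varepsilon$-close in $C^1$ to $\Psi|_Q$. All other bricks in $C_T$ get the letter $1$.

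Fix a color $j$. By Lemma~\ref{lem:separate} we can list its bricks in $C_T$ as $Q_1,Q_2,\ldots$ in the order of increasing $h_j(c_Q)$, and the numbers $a_k:=\exp h_j(c_{Q_k})$ satisfy the hypothesis of Lemma~\ref{lem:lacunary}. Apply that lemma to the arcs $I_{l(Q_k)}$, and let $\alpha_j$ be the common point of the resulting intervals $J_k$. Then every brick $Q\subset C_T$ of color $j$ satisfies
\begin{equation}\label{eq:letter}
e^{i\varphi_j(c_Q)}\in I_{l(Q)}.
\end{equation}

\emph{The estimate.} Let $x$ be deep in $U$. Let $\alpha\in[0,4\pi]^{N+1}$ be any parameter for which \eqref{eq:letter} holds for the bricks containing $x$. Consider such a brick $Q$, of color $j$, and a point $x'\in Q\cap\supp\chi_j$. On the segment from $c_Q$ to $x'$ we have $w_j\ge\kappa$. So \eqref{eq:slow} gives $|\varphi_j(x')-\varphi_j(c_Q)|\le\ell$, and hence $e^{i\varphi_j(x')}\in I'_{l(Q)}$. Therefore
\[w_j\cdot G_j(\,\cdot\,,e^{i\varphi_j})=\chi_j\cdot g_{l(Q)}(\,\cdot-b_Q)\quad\text{on all of }Q.\]
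Since the $\chi_j$ sum to $1$ and depend only on $n$, it follows that
\[\Big\|\sum_jw_j\,G_j(\,\cdot\,,e^{i\varphi_j})-\Psi\Big\|_x=O(\varepsilon).\]
By the chain rule and \eqref{eq:slow} we also have
\[\big\|w_j\,(\Theta_j-G_j)(\,\cdot\,,e^{i\varphi_j})\big\|_x=O(\varepsilon)\,\big(1+w_j(x)|d\varphi_j(x)|\big)=O(\varepsilon).\]
Together these give $\|\Psi_\alpha-\Psi\|_x=O(\varepsilon)$, which is at most $\eta$ for small $\varepsilon$. This proves Point~\ref{app1}.

For Point~\ref{app2}, choose $k$ such that each brick in $C_T$ that meets $K$ is among the first $k$ bricks of its color. Choose $R$ such that $B_R$ contains the first $k$ bricks of every color. The two pairs assign the same letters to these bricks, so for each color they produce the same interval $J_k$. Hence \eqref{eq:letter} holds for these bricks for every $\alpha$ on the segment. This is all that the estimate used.
\end{proof}

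\section{Realization theorems}

We now combine the preceding results. In Section~\ref{sec:algebraic} we exhibit the maps $\Psi_\alpha$ as restrictions of one regular map to leaves of an algebraic foliation, and deduce Theorem~\ref{C}. In Section~\ref{sec:closing} we pass to closed manifolds.

\subsection{A universal algebraic foliation}\label{sec:algebraic}

Let $\cP$ be the nonsingular variety of dimension $6N+2$ with coordinates
\[x_p,\ y_p,\ \lambda_p\in\IR,\quad\xi_p\in S^1\quad(1\le p\le N),\qquad\varphi_j\in\IR,\quad\zeta_j\in S^1\quad(0\le j\le N).\]
On it we have the regular functions
\[\beta_{jp}:=\frac{4^p\,y_p\lambda_p}{1+\lambda_p^2\,\frac12\big(1-\operatorname{Re}(\xi_pe^{-2\pi io_j})\big)},\]
whose denominators are at least $1$. With $c:=N\log4$, consider the Pfaffian system
\begin{equation}\label{eq:pfaff}
\begin{gathered}
dy_p=c\,y_p\,dx_p,\qquad d\lambda_p=3c\,y_p^3\lambda_p\,dx_p,\qquad d\xi_p=2\pi i\,\xi_p\,dx_p,\\
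d\varphi_j=\varphi_j\sum_p\beta_{jp}\,dx_p,\qquad d\zeta_j=i\zeta_j\,d\varphi_j.
\end{gathered}
\end{equation}
It defines an algebraic subbundle of $T\cP$ of rank $N$. For arbitrary initial values at $x=0$, marked by a superscript $0$, it is solved on all of $\IR^N$ by
\begin{gather*}
y_p=y_p^0e^{cx_p},\qquad\lambda_p=\lambda_p^0\exp\big(y_p^3-(y^0_p)^3\big),\qquad\xi_p=\xi^0_pe^{2\pi ix_p},\\
\varphi_j=\varphi^0_j\exp\Big(\sum_p\int_0^{x_p}\beta_{jp}\Big),\qquad\zeta_j=\zeta^0_je^{i(\varphi_j-\varphi_j^0)}.
\end{gather*}
Here we used that $\beta_{jp}$ becomes a function of $x_p$ alone once the first line is substituted.

Let $\cP_0:=\{x=0\}$, which has dimension $5N+2$. The above formulas give a diffeomorphism $\IR^N\times\cP_0\to\cP$. So \eqref{eq:pfaff} is an algebraic foliation. Its leaves are graphs over $\IR^N$, and they are the fibers of a submersion $\cP\to\cP_0$.

Let $L_\alpha$ be the leaf with initial values
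\[y_p^0=1,\quad\lambda_p^0=e,\quad\xi^0_p=1,\quad\varphi_j^0=\alpha_j,\quad\zeta^0_j=e^{i\alpha_j}.\]
Comparing with \eqref{eq:h}, we see that $\varphi_j=\alpha_je^{h_j}$ and $\zeta_j=e^{i\varphi_j}$ on $L_\alpha$. A trigonometric polynomial $\Theta(\xi;\zeta)$ is a regular map $\cP\to\IE$, and its restriction to $L_\alpha\cong\IR^N$ is the map $\Psi_\alpha$ from \eqref{eq:family}.

\begin{thm}\label{thm:algebraic}
There are a nonsingular variety $V$ of dimension $11n+7$, an $n$-dimensional algebraic foliation $\cD\subset TV$, and a regular map $\pi\colon V\to\IR^N$ with the following properties.
\begin{enumerate}
\item\label{alg1} The differential $d\pi$ is injective on $\cD$.
\item\label{alg2} The leaves of $\cD$ are the connected components of the fibers of a smooth submersion.
\item\label{alg3} One connected component of $V$ contains, for every connected $n$-manifold $M$, a leaf diffeomorphic to $M$.
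\end{enumerate}
\end{thm}

\begin{proof}
Take $\eta$ from Lemma~\ref{lem:stable}. Then take $T$ and $\Theta=(\mathbf A,\mathbf u)\colon\cP\to\IE$ from Theorem~\ref{thm:approx}.

On $\cP\times\Gr$ consider the algebraic foliation $\cG$ with leaves $L\times\Gr$, where $L$ runs through the leaves of \eqref{eq:pfaff}. Consider also the regular section
\[\sigma:=\big((1-P)\mathbf AP,\ P\mathbf u\big)\]
of the algebraic bundle $\cE$. Let $V$ be the set of zeros of $\sigma$ at which $d\sigma|_\cG$ is onto $\cE$ and $dx$ is injective on $\cD:=\ker(d\sigma|_\cG)$. These are maximal rank conditions, so $V$ is Zariski open in the zero set of $\sigma$. In a Zariski local frame of $\cE$ the components of $\sigma$ have independent differentials along $V$. The rank of $\cG$ exceeds that of $\cE$ by $n$. Hence $V$ is a nonsingular variety of dimension $n+(5N+2)=11n+7$, and $\cD=TV\cap\cG$ is an algebraic subbundle of rank $n$.

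The bundle $\cD$ is the kernel of the differential of the composition $V\to\cP\to\cP_0$. By counting dimensions this composition is a submersion. So $\cD$ is integrable and Point~\ref{alg2} holds. Point~\ref{alg1} holds for $\pi:=x$. Note that $V\cap(L_\alpha\times\Gr)$ is exactly the manifold of good zeros of the section $\sigma_{\Psi_\alpha}$ from \eqref{eq:section}.

We turn to Point~\ref{alg3}. Let $x_0$ be the point from Lemma~\ref{lem:embed}, and let $K$ be the closed unit ball about it. Take $R>|x_0|+1$ as in Theorem~\ref{thm:approx}.\ref{app2}. Using Lemma~\ref{lem:embed} with the radius $R+N+1$, we regard every connected $n$-manifold $M$ as an $\eta$-flat submanifold through $x_0$. By \eqref{eq:Lambda} the pairs $(U_M,\Psi_M)$ are bounded. They satisfy $U_M\subset C_T$, and they all agree inside $B_R$.

Fix $M$ and put $\alpha:=\alpha(U_M,\Psi_M)$. Since $1+\sqrt N<N+1$, all points of all disks $\Delta_m$ are deep in $U_M$. By Theorem~\ref{thm:approx}.\ref{app1} and Lemma~\ref{lem:stable} we obtain a smooth map
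\[M\to V\cap(L_\alpha\times\Gr)\subset\IR^N\times\Gr,\qquad m\mapsto z(m,\Psi_\alpha).\]
Its first component is a section of the tubular neighborhood of $M$ which moves points by at most $\frac12$. The map is therefore a proper embedding into $\IR^N\times\Gr$. Its image is closed in the $n$-manifold $V\cap(L_\alpha\times\Gr)$, it is open there because it has dimension $n$, and it is connected. So it is a leaf of $\cD$.

Finally let $M_1$ and $M_2$ be two manifolds, with parameters $\alpha^{(1)}$ and $\alpha^{(2)}$. They have the same normal disk $\Delta_{x_0}\subset K$. By Theorem~\ref{thm:approx}.\ref{app2} and Lemma~\ref{lem:stable}, the point
\[z(x_0,\Psi_\alpha)\in V\cap(L_\alpha\times\Gr)\]
is defined for all $\alpha$ on the segment from $\alpha^{(1)}$ to $\alpha^{(2)}$ and depends continuously on $\alpha$. This gives a path in $V$ from the leaf of $M_1$ to the leaf of $M_2$.
\end{proof}

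\subsection{Foliations of closed manifolds}\label{sec:closing}

For $k\ge1$ let $\Aff_k$ be the group $\IR^k\times\IR_{>0}$ with multiplication $(b,r)(b',r')=(b+rb',rr')$. We first recall a locally free action of this group on a closed manifold.

Let $G:=(\IR^k\times\IR^k)\rtimes\IR_{>0}$, where $r$ acts by $r$ on the first factor and by $r^{-1}$ on the second. The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ has eigenvalues $r_0>1$ and $r_0^{-1}$, so some lattice $\Gamma_0\subset\IR^2$ is invariant under $\operatorname{diag}(r_0,r_0^{-1})$. Then $\Gamma:=\Gamma_0^k\rtimes r_0^{\IZ}$ is a cocompact discrete subgroup of $G$, and
\[W_k:=\Gamma\backslash G\]
is a closed connected real-analytic manifold of dimension $2k+1$. The subgroup $\Aff_k=(\IR^k\times0)\rtimes\IR_{>0}$ acts on it from the right with discrete stabilizers. Let $\mathsf T_a$ be the vector field of the translations in direction $a\in\IR^k$, and let $\mathsf H$ be that of the dilations $(0,e^t)$. The fields $\mathsf T_{e_1},\ldots,\mathsf T_{e_k},\mathsf H$ are analytic and pointwise linearly independent.

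\begin{thm}\label{thm:closing}
Let $V$ be a nonsingular variety with an $n$-dimensional algebraic foliation $\cD$. Let $\pi\colon V\to\IR^k$ be a regular map whose differential is injective on $\cD$.\footnote{The inclusion of $V$ into its ambient space is always such a map.} Foliate $V\times W_k$ by the sets $L\times\{w\}$, where $L$ is a leaf of $\cD$.

Then $V\times W_k$ is isomorphic, as a real-analytic foliated manifold, to an open saturated subset of a closed manifold with a real-analytic foliation.
\end{thm}

\begin{proof}
For $z\in V$ let $\gamma(z)$ be the orthogonal projection of $\IR^k$ onto the $n$-plane $d\pi(\cD_z)$. This is a regular map to a Grassmannian. Choose $Z\supset V$ by Corollary~\ref{cor:compactify}, so that $\gamma$ extends to $Z$. We will construct the foliation on $Z\times W_k$.

For $a\in\IR^k$ let $v_a$ be the vector field on $V$ determined by
\[v_a\in\cD,\qquad d\pi(v_a)=\gamma a.\]
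It is regular by Cramer's rule, and it is linear in $a$. Write $v_{e_1},\ldots,v_{e_k}$ in the coordinates of the ambient space of $Z$, take a common denominator without zeros on $V$, and multiply it by a polynomial whose zero set in $Z$ is $Z\setminus V$. We get a polynomial $q$ whose zero set in $Z$ is exactly $Z\setminus V$, and such that $qv_a$ is the restriction of a polynomial map $\tilde v_a$. Since $V$ is dense, $\tilde v_a$ is an analytic vector field on $Z$, linear in $a$.

Put $\rho:=q^2$. Define the analytic map $F:=(\pi,\rho)\colon V\to\Aff_k$ and the analytic diffeomorphism
\[\Phi\colon V\times W_k\to V\times W_k,\qquad\Phi(z,w):=(z,\,w\cdot F(z)).\]
We have $F(z)^{-1}F(z')=\big((\pi(z')-\pi(z))/\rho(z),\ \rho(z')/\rho(z)\big)$. Differentiating in $z'$ gives
\[d\Phi(v,0)=v+\rho^{-1}\big(\mathsf T_{d\pi(v)}+d\rho(v)\,\mathsf H\big)\qquad\text{for }v\in T_zV.\]
The vectors $\rho v_a$ with $a\in\image\gamma(z)$ make up $\cD_z$, and for them this formula reads
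\begin{equation}\label{eq:extend}
d\Phi(\rho v_a,0)=q\,\tilde v_a+\mathsf T_a+2\,dq(\tilde v_a)\,\mathsf H.
\end{equation}

The right hand side of \eqref{eq:extend} is analytic on all of $Z\times W_k$. It defines a bundle map from the rank $n$ bundle $\image\gamma$ to $T(Z\times W_k)$. This map is injective at every point, because of the term $\mathsf T_a$ and the independence of $\mathsf T_{e_1},\ldots,\mathsf T_{e_k},\mathsf H$. Its image $\cF$ is thus an analytic subbundle of rank $n$.

On the dense open set $V\times W_k$ the bundle $\cF$ is the image of $\cD$ under $\Phi$, so it is involutive there. By continuity it is involutive everywhere, and so it defines a real-analytic foliation. For $z\in Z\setminus V$ we have $q(z)=0$, so $\cF$ is tangent to the closed submanifold $\{z\}\times W_k$. Hence $(Z\setminus V)\times W_k$ is saturated, and so is its complement. The map $\Phi$ is the required isomorphism.
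\end{proof}

\begin{thm}\label{thm:main}
There is a closed connected real-analytic manifold $X_n$ of dimension $15n+10$ with an $n$-dimensional real-analytic foliation $\cF_n$ such that every connected $n$-manifold is diffeomorphic to an embedded leaf of $\cF_n$ without holonomy.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:closing} to the triple $(V,\cD,\pi)$ from Theorem~\ref{thm:algebraic}, with $k=N$. The resulting closed manifold $Z\times W_N$ has dimension
\[(11n+7)+(2N+1)=15n+10.\]
Let $V_0\subset V$ be the component from Theorem~\ref{thm:algebraic}.\ref{alg3}, and let $X_n$ be the component of $Z\times W_N$ containing $V_0\times W_N$. Then every connected $n$-manifold is diffeomorphic to a leaf in the open saturated set $V_0\times W_N\subset X_n$. By Theorem~\ref{thm:algebraic}.\ref{alg2} the foliation of this set is given by a submersion. So its leaves are embedded and have no holonomy.
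\end{proof}

\begin{cor}\label{cor:sondow}
For $q\ge14n+10$, every connected $n$-manifold is diffeomorphic to a leaf of a real-analytic foliation of codimension $q$ on a closed manifold.
\end{cor}

\begin{proof}
Take the product of $X_n$ with a torus foliated by points.
\end{proof}

\section{Concluding remarks and open questions}

We end with three problems that our construction does not settle.

Let $q(n)$ be the least number such that every connected $n$-manifold is diffeomorphic to a leaf of some smooth foliation of that codimension on a closed manifold. Theorem~\ref{thm:main} shows that $q(n)$ is finite. We have $q(2)=1$ by \cite{CC}, and together with Ghys's theorem we obtain
\[2\le q(n)\le14n+10\qquad\text{for }n\ge3.\]
We have not tried to optimize the upper bound. However, our method spends at least one transverse dimension on each color, so it cannot give a bound independent of $n$.

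\begin{question}\label{q:codim}
Is $q(n)$ bounded? Is every manifold a leaf in codimension two?
\end{question}

Both Lemma~\ref{lem:embed} and Theorem~\ref{thm:closing} stretch the manifold strongly towards infinity. Some change of the metric is unavoidable, because Attie and Hurder \cite{AH} showed that leaves of $C^1$-foliations of compact manifolds satisfy an entropy bound, which restricts the number of different shapes of large balls.

\begin{question}
Is every connected Riemannian manifold of bounded geometry and finite entropy in the sense of \cite{AH} quasi-isometric to a leaf of a smooth foliation of a closed manifold?
\end{question}

Finally, the leaves that we produce are embedded, and $\cF_n$ is far from minimal. The topology of a leaf of a minimal foliation has to recur, up to holonomy, so one expects genuine restrictions in that case.

\begin{question}
Which manifolds are leaves of minimal foliations of closed manifolds, if the codimension is arbitrary?
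\end{question}

\end{document}
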